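\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\varepsilon}

\title{Maximal Complexity of Topological Conjugacy for Axiom A Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Foreman asked for the complexity of topological conjugacy of Axiom~A systems. We show that on every closed manifold of dimension at least four it is as large as it could be: it is a complete orbit equivalence relation. It is not Borel from dimension three on, and it is not classifiable by countable structures from dimension two on. All of this already happens for diffeomorphisms whose non-wandering set consists of finitely many hyperbolic fixed points, with no cycles. The proof breaks one saddle connection at infinitely many separated scales, each of which carries its own moduli of stability.
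\end{abstract}

\section{Introduction}
Our aim is to establish the following result.

\begin{thm}[Axiom A diffeomorphisms cannot be classified]\label{thm:main}
Let $M$ be a closed connected manifold of dimension $m$. Let $\A(M)$ be the set of $C^\infty$-diffeomorphisms of $M$ whose non-wandering set consists of finitely many hyperbolic fixed points, with no cycles. Then topological conjugacy on $\A(M)$ is
\begin{enumerate}
\item not classifiable by countable structures, if $m\geq 2$;
\item complete analytic, and hence not Borel, if $m\geq 3$;
\item a complete orbit equivalence relation, if $m\geq 4$.
\end{enumerate}
\end{thm}

Every map in $\A(M)$ satisfies Axiom~A, is $\Omega$-stable and has zero entropy. Its recurrent dynamics is trivial, so all of the complexity lies in the way the invariant manifolds of the fixed points meet. The terms from descriptive set theory are recalled in Subsection~\ref{ss:borel}. Informally, (i) excludes complete invariants such as numbers, countable groups or countable graphs. Statement (iii) says that classifying these maps is as hard as classifying the orbits of any Polish group action. Conjugacy of diffeomorphisms is the restriction of such an orbit relation. So (iii) is optimal, and it holds equally for the class of all Axiom~A diffeomorphisms of $M$.

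In 1962 Smale~\cite{Sm62} proposed to classify diffeomorphisms up to topological conjugacy, and Axiom~A became the central hypothesis of his programme. Axiom~A maps that satisfy strong transversality are structurally stable, so they fall into countably many classes. Without transversality there are moduli. Palis~\cite{Palis} found that a heteroclinic tangency makes a ratio of logarithms of eigenvalues a topological invariant. De Melo~\cite{dM}, and de Melo and van Strien~\cite{dMvS}, then studied when an Axiom~A surface diffeomorphism has only finitely many moduli.

Hazard, Martens and Tresser~\cite{HMT} showed that H\'enon-like maps of zero entropy have infinitely many moduli. Their idea is the starting point of this paper. One places heteroclinic tangencies at widely separated scales, and varies the invariant attached to each by a perturbation that leaves the others untouched. They deduce that no family with finitely many parameters contains every topological type.

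Infinitely many moduli do not rule out a classification, since a sequence of real numbers is a perfectly good invariant. Genuine obstructions came from descriptive set theory. Foreman and Gorodetski~\cite{FG} proved that conjugacy of diffeomorphisms has no complete numerical invariants in dimension at least two, and is not Borel in dimension at least five. They, and independently Vejnar, later removed the restriction on dimension in the second statement. See~\cite{Peng} for this history and for the non-classifiability by countable structures of minimal homeomorphisms of the torus. Recently Dai, Deng, Shi, Wu and Yang~\cite{DDSWY} showed that conjugacy of minimal systems on arbitrary compact metric spaces is a complete orbit equivalence relation. To our knowledge none of these constructions produces Axiom~A maps. Foreman~\cite[Question 1.4]{OQ} asked:

\medskip
\noindent\emph{{\bf Q1:} ``What is the complexity of the relation of topological conjugacy of Axiom~A systems?''}
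\medskip

Theorem~\ref{thm:main} answers {\bf Q1} exactly in every dimension $m\geq4$. In dimensions two and three it gives lower bounds only.

Let us explain how the moduli enter. We start with two saddles $p$ and $q$ such that $W^u(p)$ and $W^s(q)$ coincide along a sphere. We lift $W^u(p)$ off $W^s(q)$ along infinitely many small bumps. By the mechanism behind the Palis invariant, a conjugacy must asymptotically respect the heights of the bumps. If there is one bump at each scale, the heights form a sequence of independent moduli, as in~\cite{HMT}. However, this sequence is invariant only up to errors tending to zero, and that gives~(i).

For (ii) and (iii) the same moduli are an obstacle. One would like to encode a compact set as the set on which the bumps accumulate. But a conjugacy can only permute the finitely many bumps of a given scale, and homeomorphic compact sets need not have finite approximations that can be matched. We overcome this by redundancy. At each scale we use very many bumps, whose sizes are graded so steeply that any discrepancy in counting is absorbed by a negligible change of size. The compact sets used for (iii) are fans of segments which encode a metric space.

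Several ingredients have precedents. We extend homeomorphisms by Klee's trick~\cite{Klee}. Approximating a measure-preserving homeomorphism by permutations goes back to Lax~\cite{Lax}, and is used for a Borel reduction in~\cite{DDSWY}. Passing a surplus down through rapidly growing layers is familiar from non-amenable geometry~\cite{Whyte}. The back-and-forth argument in the appendix is modelled on the uniqueness of the Lelek fan~\cite{BO,Ch}.

We leave the following question open.

\medskip
\noindent\emph{{\bf Q2:} ``Is conjugacy of Axiom~A diffeomorphisms Borel in dimension two? Is it a complete orbit equivalence relation in dimension three?''}
\medskip

Section~\ref{s:prelim} sets up the saddle connection and gives one sufficient and one necessary condition for two of its perturbations to be conjugate. Section~\ref{s:main} constructs three families, one for each part of the theorem. Appendix~\ref{s:fans} contains the encoding of metric spaces.

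\section{Preliminaries}\label{s:prelim}
\subsection{Notations and Conventions}
Throughout, $m\geq2$ and $k=m-1$. We write $f\sim f'$ if $f$ and $f'$ are topologically conjugate. A map is \emph{supported} in an open set if it is the identity off a compact subset of that set. By the Alexander trick, a homeomorphism $\Psi$ supported in an open ball is joined to the identity by an isotopy $\Psi_t$ supported in that ball, with $\Psi_0=\id$ and $\Psi_1=\Psi$.

In each dimension, $\chi$ denotes a smooth radial function which is non-increasing in the radius, is positive exactly on the open unit ball, and has $\chi(0)=1$. We abbreviate lower semicontinuous to l.s.c., and put $e^{-\infty}=0$.

\subsection{Borel Reducibility}\label{ss:borel}
An equivalence relation $\mathcal E$ on a Polish space \emph{reduces} to another one $\mathcal E'$ if there is a Borel map $R$ such that $a\,\mathcal E\,b$ if and only if $R(a)\,\mathcal E'R(b)$. The relation $\mathcal E$ is \emph{classifiable by countable structures} if it reduces to isomorphism of countable graphs. It is a \emph{complete orbit equivalence relation} if it reduces to the orbit relation of some Borel action of a Polish group, and every such orbit relation reduces to it.

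The set $\A(M)$ is open in the $C^\infty$-topology~\cite{Sm70}, so it is Polish. By inclusion, conjugacy on any Borel set of diffeomorphisms reduces to the orbit relation of $\mathrm{Homeo}(M)$ acting on itself by conjugation. So only lower bounds have to be proved. We use three known results.

\begin{thm}[Hjorth~\cite{Hj}]\label{thm:hjorth}
The relation $c_n-c_n'\to0$ on $[0,1]^\NN$ is not classifiable by countable structures.
\end{thm}

This is usually stated on $\RR^\NN$. That version reduces to ours by sending $(c_n)$ to the double sequence $\min\{1,\max\{0,c_n-i\}\}$, where $n\in\NN$ and $i\in\ZZ$.

\begin{thm}[Camerlo--Gao~\cite{CG}, Friedman--Stanley~\cite{FS}]\label{thm:cg}
Isomorphism of countable graphs is complete analytic, and it reduces to homeomorphism of non-empty closed subsets of the Cantor set.
\end{thm}

\begin{thm}[Gao--Kechris~\cite{GK}]\label{thm:gk}
Isometry of complete separable metric spaces is a complete orbit equivalence relation.
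\end{thm}

We code such a space as the completion $X_d$ of a pseudometric $d$ on $\NN$. Replacing $d$ by $d/(1+d)$, we always assume that $d\leq1$.

\subsection{A Flat Saddle Connection}\label{ss:model}
Glue two copies of $\RR^k\times\RR$, with coordinates $(x,u)$ and $(x^*,v)$, by
\[
x^*=x/|x|^2,\qquad v=|x|^4u\qquad(x\neq0).
\]
The function $y=u+v$ identifies the result with $S^k\times\RR$. Consider the flow given in the two charts by
\begin{equation}\label{eq:flow}
(x,u)\mapsto(2^tx,4^{-t}u),\qquad (x^*,v)\mapsto(2^{-t}x^*,4^tv).
\end{equation}
Its fixed points are the origins $p$ and $q$ of the two charts. On the sphere $S=\{y=0\}$ all other orbits run from $p$ to $q$. The manifolds $W^s(p)=\{x=0\}$ and $W^u(q)=\{x^*=0\}$ are curves. Along the flow $|y|$ decreases where $|x|<1$ and increases where $|x|>1$. Hence
\[
V=(1+y^2)\,\frac{1-|x|^2}{1+|x|^2}
\]
decreases strictly along non-constant orbits. Its critical points are $p$ and $q$, and they are nondegenerate.

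Embed $\{|y|<2\}$ in $M$ and extend $V$ from $\{|y|\leq3/2\}$ to a Morse function on $M$. Extend the flow from $\{|y|\leq1\}$ to a flow on $M$ whose fixed points are hyperbolic and along whose other orbits $V$ decreases strictly. Every orbit not contained in $S$ leaves $\{|y|\leq1\}$. So Smale's transversality argument~\cite{Sm61}, performed outside this set, lets us assume that $W^u(p')$ is transverse to $W^s(q')$ for all pairs of fixed points $(p',q')\neq(p,q)$. In particular each branch of $W^s(p)$ lies in the basin of a source, and each branch of $W^u(q)$ lies in the basin of a sink. Let $\Phi$ be the time-one map.

Fix a unit vector $x_0$ and let $B_1=\{|x-x_0|<1/4,\ |u|<\delta_1\}$. For small $\delta_1$ two things hold. First, $V$ is smaller everywhere on $\Phi(\overline{B_1})$ than anywhere on $\overline{B_1}$. So for every diffeomorphism $\tau$ supported in $B_1$ the function $V$ is a strict Lyapunov function for $\Phi\circ\tau$, and $\Phi\circ\tau\in\A(M)$. Second, by~\eqref{eq:flow} and the openness of basins:
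\begin{itemize}
\item[(R)] Each half $\overline{B_1}\cap\{\pm u>0\}$ lies in the $\Phi$-basins of one source and of one sink.
\end{itemize}

Let $\Delta=\{|x-x_0|<1/8\}$ and $B=\Delta\times(-\delta,\delta)$, where $\delta\ll\delta_1$. Choose $\tau$ supported in $B_1$, preserving $x$ and the sign of $u$, and equal to $(x,u)\mapsto(x,|x|^{-4}u)$ on $\overline B$. Put $f_0=\Phi\circ\tau$ and $\eta=1/5$. The sets $f_0^j(\overline B)$, $j\in\ZZ$, are pairwise disjoint. For $(x,u)\in\overline B$ and $j\geq1$ with $4^j|u|\leq\eta$ we have:
\begin{itemize}
\item[(P)] $f_0^{-j}(x,u)=(2^{-j}x,4^ju)$ in the chart at $p$;
\item[(Q)] $f_0^{j}(x,u)=(2^{-j}x^*,4^ju)$ in the chart at $q$.
\end{itemize}

Fix a smooth function $\beta\colon\RR\to[0,1]$ with compact support in $|u|<\delta/2$, equal to $1$ for $|u|\leq\delta/4$, and with $|\beta'|\leq5/\delta$.

\begin{defn}
A \emph{profile} is a smooth function $\varphi\colon\Delta\to[0,\delta/100]$ with compact support. It defines a diffeomorphism $\sigma_\varphi$ supported in $B$, and a map $f_\varphi\in\A(M)$, by
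\[
\sigma_\varphi(x,u)=(x,u+\varphi(x)\beta(u)),\qquad f_\varphi=f_0\circ\sigma_\varphi .
\]
\end{defn}

\subsection{Heights as Topological Invariants}
We first show that two profiles which agree asymptotically at small heights give conjugate maps.

\begin{prop}\label{prop:suff}
Let $\varphi,\varphi'$ be profiles and let $\Psi$ be a homeomorphism supported in $\Delta$. Suppose that $\varphi/2\leq\varphi'\circ\Psi\leq2\varphi$, and that $\varphi'(\Psi x)/\varphi(x)\to1$ uniformly as $\varphi(x)\to0^+$. Then $f_\varphi\sim f_{\varphi'}$.
\end{prop}
\begin{proof}
Write $a=\varphi(x)$ and $a'=\varphi'(\Psi x)$. Let $\gamma$ be $0$ on $(-\infty,1/8]$, be $1$ on $[7/8,\infty)$, and be affine in between. Put
\[
H_0(x,u)=\bigl(x,\ u-(a'-a)\,\gamma(-u/a)\,\beta(u)\bigr)
\]
if $a>0$, and $H_0(x,u)=(x,u)$ if $a=0$. This map is continuous because $|a'-a|\leq a$. Its slope in $u$ is at least $1-\frac23-\frac1{20}$, so it is a homeomorphism supported in $B$.

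Let $H_1(x,u)=(\Psi_{t(u)}x,u)$, where $t$ is continuous, equals $1$ for $|u|\leq\delta/2$ and vanishes near $\pm\delta$. Then $\sigma_{\varphi'}H_1=H_1\sigma_{\varphi'\circ\Psi}$. Define
\[
H^-=H_1H_0,\qquad H^+=\sigma_{\varphi'}H^-\sigma_\varphi^{-1}=H_1\,\sigma_{\varphi'\circ\Psi}\,H_0\,\sigma_\varphi^{-1}.
\]
For $|u|\leq\delta/8$ and $a>0$ the second coordinates of $H^-(x,u)$ and $H^+(x,u)$ are, respectively,
\[
u-(a'-a)\gamma(-u/a)\qquad\text{and}\qquad u+(a'-a)\bigl(1-\gamma(1-u/a)\bigr).
\]
Each equals $u$ if $|u|\leq a/8$. Otherwise $a<8|u|$, and each differs from $u$ by at most $8|u|\,|a'/a-1|$. Hence $H^\pm$ preserve the sign of $u$, and
\begin{equation}\label{eq:ratio}
\text{the second coordinate of }H^\pm(x,u)\text{ is }u(1+o(1))\text{ as }u\to0,
\end{equation}
uniformly in $x$.

Define $h=f_0^{-j}H^-f_0^{j}$ on $f_0^{-j}(B)$ for $j\geq0$, and $h=f_0^{j}H^+f_0^{-j}$ on $f_0^{j}(B)$ for $j\geq1$. Let $h=\id$ elsewhere. This is a bijection of $M$. It satisfies $hf_\varphi=f_{\varphi'}h$, because $H^+\sigma_\varphi=\sigma_{\varphi'}H^-$.

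It remains to show that the displacement of $h$ on $f_0^{j}(B)$ tends to $0$ as $|j|\to\infty$. Then $h$ is a uniform limit of continuous maps, and hence a homeomorphism of the compact manifold $M$. We treat the past. The future is the same, with (Q) in place of (P).

Take $z_j=(x_j,u_j)\in B$ and $z_j'=H^-z_j$. We must show that the distance between $f_0^{-j}z_j$ and $f_0^{-j}z_j'$ tends to $0$. Passing to a subsequence, we may assume that $z_j$ converges and that one of three cases holds.
\begin{itemize}
\item $u_j\not\to0$. By (R), the limits of $z_j$ and $z_j'$ lie in the basin of the same source. Both $f_0^{-j}z_j$ and $f_0^{-j}z_j'$ converge to that source.
\item $4^j|u_j|\leq\eta/2$ for all $j$. The claim follows from (P) and~\eqref{eq:ratio}.
\item $u_j\to0$ and $4^j|u_j|>\eta/2$ for all $j$. Let $i_j<j$ be maximal with $4^{i_j}|u_j|\leq\eta/2$, so that $i_j\to\infty$. By (P) and~\eqref{eq:ratio}, along a further subsequence $f_0^{-i_j}z_j$ and $f_0^{-i_j}z_j'$ converge to one point of $W^s(p)\setminus\{p\}$. This point lies in the basin of a source, where the backward iterates of $f_0$ are equicontinuous. The claim follows.\qedhere
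\end{itemize}
\end{proof}

For the converse we separate the scales. Fix integers $L_1<L_2<\cdots$ with $L_{n+1}-L_n\to\infty$, and put $a_n=4^{-L_n}$.

\begin{defn}
The \emph{bumps} of a profile $\varphi$ are the components of $\{\varphi>0\}$. The \emph{height} of a bump $D$ is $A(D)=\max_D\varphi$. The profile is \emph{graded} if its bumps fall into finite non-empty sets, called \emph{levels} and indexed by $n\geq1$, such that every bump of level $n$ has
\[
A(D)=a_n(1+c(D)),\qquad c(D)\in[0,1].
\]
We call $c(D)$ the \emph{colour} of $D$.
\end{defn}

Let $\mathcal O$ be the quotient of $\RR^k\setminus\{0\}$ by $x\mapsto2x$. The ball $\overline\Delta$ embeds in $\mathcal O$, and we regard it as a subset. The next proof adapts the argument of Palis~\cite{Palis} and de Melo~\cite{dM}.

\begin{prop}\label{prop:nec}
Let $\varphi,\varphi'$ be graded profiles with $f_\varphi\sim f_{\varphi'}$. Then there is a homeomorphism $g$ of $\mathcal O$ with the following properties.
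\begin{enumerate}
\item It maps the bumps of $\varphi$ bijectively onto those of $\varphi'$, and level $n$ onto level $n$ for all large $n$.
\item There is a function $\vartheta\colon[0,1]\to[0,1]$ such that $c(gD_i)\to\vartheta(c)$ whenever $D_i$ are distinct bumps of $\varphi$ with $c(D_i)\to c$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $hf_\varphi=f_{\varphi'}h$. By (R), an orbit which joins two saddles and meets $B_1$ runs from $p$ to $q$. All other connections between saddles are transverse connections of the flow, and have dimension at most $m-2$. So $(p,q)$ is the only pair of saddles for which $W^u\cap W^s$ contains an $(m-1)$-disc. Hence $h$ fixes $p$ and $q$.

Parametrise $W^u(p)$ by $\iota(x)=f_\varphi^n(2^{-n}x,0)$, where $x\in\RR^k$ and $n$ is large. Then $\iota(x)=(x,0)$ on $\Delta$. A conjugacy maps small local unstable manifolds into local unstable manifolds. So $h$ induces a homeomorphism $\tilde g$ of $\RR^k$ commuting with $x\mapsto2x$. Let $g$ be the induced map of $\mathcal O$.

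For $x\neq0$, the point $\iota(x)$ fails to lie in $W^s(q)$ exactly when $x\in2^jD$ for some $j\in\ZZ$ and some bump $D$. Hence $\tilde g(D)=2^{j(D)}D'$, where $D\mapsto D'=gD$ is a bijection between the bumps. The integers $j(D)$ are bounded, since $\tilde g(\overline\Delta)$ is a compact subset of $\RR^k\setminus\{0\}$.

For $|s|\leq\eta$, write $[0,s]$ for the arc of $W^u(q)$ from $q$ to the point with $v=s$. Choose $s_0\in(0,\eta/2)$ such that, for $0<s\leq s_0$, we have $h([0,s])=[0,\Theta(s)]$ with $0<|\Theta(s)|<\eta/2$.

Suppose that $D_i$ are distinct bumps and that $4^{t_i}A(D_i)\to s\in(0,s_0]$, where $t_i\in\ZZ$. Then $t_i\to\infty$. On $\overline{D_i}$ the function $\varphi$ takes every value in $[0,A(D_i)]$. By (Q), the sets $f_\varphi^{t_i}(\overline{D_i}\times\{0\})$ converge to $[0,s]$ in the Hausdorff metric. Their images under $h$ are the sets
\[
f_{\varphi'}^{\,t_i+j(D_i)}\bigl(\overline{D_i'}\times\{0\}\bigr),
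\]
so these converge to $[0,\Theta(s)]$. If $4^{t_i+j(D_i)}A(D_i')\geq\eta$ infinitely often, then by (Q) the limit would contain $[0,\eta]$, which is false. Using (Q) once more we obtain
\begin{equation}\label{eq:palis}
4^{t_i+j(D_i)}A(D_i')\to\Theta(s)>0 .
\end{equation}

Every sequence of distinct bumps has a subsequence for which such $t_i$ exist. So $A(D')/A(D)$ is bounded above and away from zero. Since $a_{n+1}/a_n\to0$, level $n$ is mapped into level $n$ for large $n$. The same holds for $h^{-1}$, which proves (i).

If $c(D_i)\to c$, we can take $s=4^{-i_0}(1+c)$ with $i_0$ fixed. By~\eqref{eq:palis}, every limit point $c'$ of $c(D_i')$ satisfies $1+c'\in4^\ZZ\,\Theta(s)$. At most one $c'\in[0,1]$ does so. This proves (ii).
\end{proof}

\section{The Main Construction}\label{s:main}
From now on we rescale the coordinate on $\Delta$ affinely, so that $\Delta$ is the ball of radius $200$ about the origin of $\RR^k$. We identify $\RR$ with the first coordinate axis. There are three steps.
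\begin{itemize}
\item[(A)] We place round bumps at the isolated points of a fixed compact set, and determine when two choices of colours give conjugate maps.
\item[(B)] We let these points accumulate on a Cantor set, and give them weights which can be matched along a measure-preserving homeomorphism. Used as colours, the weights encode a closed set.
\item[(C)] We use the weights as the lengths of elongated bumps. These accumulate on fans which encode a metric space.
\end{itemize}

\subsection{Construction of the First Family}
We begin with a version of Klee's trick.

\begin{lem}\label{lem:klee}
Let $l\geq2$ and let $Z\subset[-2,2]\subset\RR^l$ be compact. Let $D_z$ be balls of radius at most $1$ in $\RR^l$, centred at isolated points $z$ of $Z$. Assume that their closures are disjoint and meet $Z$ only at the centres, and that their radii tend to $0$. Let $\psi$ be a homeomorphism of $Z$ which permutes the centres and preserves the radii. Then $\psi$ extends to a homeomorphism, supported in the ball of radius $100$, which maps each $D_z$ isometrically onto $D_{\psi z}$.
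\end{lem}
\begin{proof}
The function equal to $\psi$ on $Z$, and to $\psi(z)$ on $\overline{D_z}\cap\RR$, is continuous on a compact set. Extend it to a continuous function $\alpha\colon\RR\to[-2,2]$. Define $\alpha'$ from $\psi^{-1}$ in the same way. Apply in turn the three maps
\[
(x_1,x_2)\mapsto(x_1,x_2+\alpha(x_1)),\quad
(x_1,x_2)\mapsto(x_1-\alpha'(x_2),x_2),\quad
(x_1,x_2)\mapsto(x_2,-x_1),
\]
leaving the other coordinates fixed. The composition extends $\psi$, and on $D_z$ it is $(z+a,b)\mapsto(\psi z+b,-a)$.

All of this takes place in the ball of radius $10$. Outside that ball we cut off the rotation by letting its angle decrease to $0$. We cut off each shear by replacing the translations along each line with the flow of a compactly supported vector field.
\end{proof}

Let $K\subset[0,1]$ be compact. Let $Z_1,Z_2,\ldots$ be disjoint finite non-empty subsets of $[0,1]\setminus K$ which converge to $K$ in the Hausdorff metric, and put $Z=K\cup\bigcup_nZ_n$. A \emph{colouring} is a function $c\colon Z\setminus K\to[0,1]$. We write $c\approx c'$ if there is a homeomorphism $\psi$ of $Z$ with
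\[
\psi(Z_n)=Z_n\ \text{ for all }n,\qquad \max_{Z_n}|c'\circ\psi-c|\to0 .
\]

\begin{thm}[First Construction]\label{thm:first}
There is a map $c\mapsto f_c\in\A(M)$, continuous for the product topology on colourings, with the following properties.
\begin{enumerate}
\item If $f_c\sim f_{c'}$ then $c\approx c'$.
\item If $c\approx c'$ via $\psi$, and either $m\geq3$ or $\psi=\id$, then $f_c\sim f_{c'}$.
\end{enumerate}
\end{thm}
\begin{proof}
Give the points of $Z_n$ level $2n$. Add a reference point $-1-1/n$ at level $2n-1$. The reference points have fixed colours, chosen so that every point of $[0,1]$ is a limit point of them.

Choose radii $\e_n\to0$ such that the balls $D_z$ of radius $\e_n$ about the points of level $n$ have disjoint closures which miss $K\cup\{-1\}$. On a ball of level $n$ put
\[
\varphi_c(x)=a_n\left[\chi\Bigl(\frac{x-z}{\e_n}\Bigr)+c(z)\,\chi\Bigl(\frac{2(x-z)}{\e_n}\Bigr)\right],
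\]
and put $\varphi_c=0$ off the balls. Take $a_n$ so small that the part of level $n$ has $C^n$-norm at most $2^{-n}\delta/100$ for every $c$. Then $\varphi_c$ is a graded profile depending continuously on $c$, and the bump $D_z$ has colour $c(z)$. Let $f_c=f_{\varphi_c}$.

(i) Take $g$ and $\vartheta$ from Proposition~\ref{prop:nec}. For large $n$, the map $g$ fixes the reference bump of level $2n-1$. Hence $\vartheta=\id$, and by compactness $c(gD)-c(D)\to0$ as the level of $D$ tends to infinity. The set $K$ is the limit of the even levels, so $g(K)=K$. Define $\psi=g$ on $K$. On $Z_n$ define $\psi$ by $gD_z=D_{\psi z}$ for large $n$, and as the identity for the other $n$. Since $\e_n\to0$, this is a homeomorphism, and it shows that $c\approx c'$.

(ii) Extend $\psi$ by the identity on the reference points and on $-1$. If $m\geq3$, let $\Psi$ be given by Lemma~\ref{lem:klee}. If $\psi=\id$, let $\Psi=\id$. On $D_z$ the ratio $\varphi_{c'}\circ\Psi/\varphi_c$ lies in $[1/2,2]$, and differs from $1$ by at most $|c'(\psi z)-c(z)|$. It equals $1$ off the concentric ball of half the radius. On that smaller ball $\varphi_c$ is at least a fixed multiple of $a_n$. So the ratio tends to $1$ as $\varphi_c\to0^+$, and Proposition~\ref{prop:suff} applies.
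\end{proof}

\subsection{Construction of the Second Family}\label{ss:second}
Let $C=(\ZZ/2)^\NN$ and $G=C\times C$. By interleaving coordinates we also identify $G$ with $(\ZZ/2)^\NN$, so that it has $2^n$ cylinders of length $n$. We identify $C$ with $C\times\{0\}\subset G$.

\begin{lem}\label{lem:haar}
Every homeomorphism $\psi_0\colon Y\to Y'$ between non-empty closed subsets of $C$ extends to a homeomorphism $T$ of $G$ which preserves Haar measure.
\end{lem}
\begin{proof}
Non-empty closed subsets of $C$ are retracts of $C$. So $\psi_0$ and $\psi_0^{-1}$ extend to continuous maps $\alpha,\alpha'\colon C\to C$. Apply in turn $(w_1,w_2)\mapsto(w_1,w_2+\alpha(w_1))$, then $(w_1,w_2)\mapsto(w_1-\alpha'(w_2),w_2)$, and then the exchange of the two factors. Each of these maps preserves Haar measure.
\end{proof}

Embed $G$ in $[0,1]$ and take $K=G$. Put $N_n=3^{n^3}$. For each cylinder $U$ of length $n$ choose points $z(U,i)\in[0,1]\setminus G$, $1\leq i\leq N_n$, within distance $1/n$ of $U$. We take all these points to be distinct, and say that $z(U,i)$ \emph{lies over} $U$. Let $Z_n$ be the set of points over the cylinders of length $n$. Fix a function $\nu\colon\NN\to\{0,1,2,\ldots\}$ which takes every value infinitely often.

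Let $(F_j)_{j\geq0}$ be a sequence of l.s.c.\ functions $G\to[0,\infty]$. Define the \emph{weight} of a point $z(U,i)\in Z_n$ by
\begin{equation}\label{eq:weight}
\ell(z(U,i))=\exp\left(-\min\Bigl\{n,\ \min_UF_{\nu(n)}+\frac{\log i}{n^2}\Bigr\}\right)\in[e^{-n},1].
\end{equation}
By lower semicontinuity, for every $w\in G$ and every $j$,
\begin{equation}\label{eq:limit}
e^{-F_j(w)}=\limsup\bigl\{\ell(z):\ z\to w,\ z\in Z_n,\ \nu(n)=j\bigr\}.
\end{equation}

\begin{lem}[Matching Lemma]\label{lem:match}
Let $(F_j)$ and $(F_j')$ be two such sequences, with weights $\ell$ and $\ell'$. Let $T$ be a homeomorphism of $G$ preserving Haar measure, and let $r\colon Z\to\RR$ be continuous. Suppose that $F_j'\circ T=F_j+r$ on $G$ for all $j$. Then $T$ extends to a homeomorphism $\psi$ of $Z$ such that $\psi(Z_n)=Z_n$ for all $n$, and
\[
\max_{Z_n}\bigl|\ell'\circ\psi-e^{-r}\ell\bigr|\to0 .
\]
\end{lem}
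\begin{proof}
Let $W$ be a union of cylinders of length $n$, and let $\mu=\min_WF_{\nu(n)}$. List the points of $Z_n$ over $W$ by decreasing weight. We claim that the $b$-th weight is
\begin{equation}\label{eq:sorted}
e^{-\mu}\,b^{-1/n^2}+O(1/n),
\end{equation}
with an absolute constant. It suffices to show that the $b$-th smallest value of $-\log\ell$ lies within $1/n$ of $\min\{n,\mu+n^{-2}\log b\}$.

For the upper bound, if $b\leq N_n$ we use the points $z(U,i)$, $i\leq b$, over a cylinder on which $\mu$ is attained. If $b>N_n$ then $n^{-2}\log b>n$ and there is nothing to prove. For the lower bound, among any $b$ points there is one with $i\geq2^{-n}b$, and for it $n^{-2}\log i\geq n^{-2}\log b-1/n$. This proves the claim.

Let $\kappa(n)$ be the largest integer in $[0,n]$ such that $T$ maps each cylinder of length $\kappa(n)$ to a union of cylinders of length $n$. Then $\kappa(n)\to\infty$. Let $W$ be a cylinder of length $\kappa(n)$. Since $T$ preserves Haar measure, there are equally many points of $Z_n$ over $W$ and over $T(W)$. Let $\psi$ match them in order of decreasing weight.

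As $\kappa(n)\to\infty$, this extends $T$ to a continuous bijection of $Z$. For every $z\in Z_n$ over $W$ we have
\[
\min_{T(W)}F'_{\nu(n)}=\min_WF_{\nu(n)}+r(z)+o(1),
\]
uniformly as $n\to\infty$, where both sides may be infinite. The lemma now follows from~\eqref{eq:sorted}.
\end{proof}

\begin{thm}[Second Construction]\label{thm:second}
If $m\geq3$, then homeomorphism of non-empty closed subsets of $C$ reduces to conjugacy on $\A(M)$.
\end{thm}
\begin{proof}
Given a closed set $Y\subset C$, let every $F_j$ be $0$ on $Y$ and $\infty$ on $G\setminus Y$. Use the weights $\ell_Y$ as a colouring. Each weight depends only on whether $Y$ meets a given cylinder. So $Y\mapsto f_{\ell_Y}$ is continuous.

If $Y$ and $Y'$ are homeomorphic, then Lemma~\ref{lem:haar} and Lemma~\ref{lem:match}, with $r=0$, give $\ell_Y\approx\ell_{Y'}$. Conversely, by~\eqref{eq:limit}, $Y$ is the set of $w\in G$ at which $\limsup_{z\to w}\ell_Y(z)>0$. So a homeomorphism which realises $\ell_Y\approx\ell_{Y'}$ maps $Y$ onto $Y'$. Now apply Theorem~\ref{thm:first}.
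\end{proof}

\subsection{Construction of the Universal Family}
Theorem~\ref{thm:fans} in the appendix attaches to each pseudometric $d$ a sequence of l.s.c.\ functions $F_j^d\colon C\to[0,\infty]$. We extend them by $\infty$ to $G$, where they remain l.s.c. Let $\ell_d$ be the weights~\eqref{eq:weight}. Each weight depends continuously on $d$.

\begin{thm}[Third Construction]\label{thm:third}
If $m\geq4$, then isometry of complete separable metric spaces reduces to conjugacy on $\A(M)$.
\end{thm}
\begin{proof}
Write the points of $\Delta$ as $(x,s)\in\RR^{k-1}\times\RR$, and note that $k-1\geq2$. Choose radii $\e_n\to0$ such that the balls $D_z\subset\RR^{k-1}$ of radius $\e_n$ about the points $z\in Z_n$ have disjoint closures which miss $G$. Put
\[
\varphi_d(x,s)=a_n\,\chi\Bigl(\frac{x-z}{\e_n}\Bigr)\,\chi\Bigl(\frac{2s}{\ell_d(z)}-1\Bigr)\qquad(x\in D_z,\ z\in Z_n),
\]
and $\varphi_d=0$ elsewhere. Since $\ell_d\geq e^{-n}$ on $Z_n$, we can choose the $a_n$, independently of $d$, so that $\varphi_d$ is a graded profile depending continuously on $d$. Its bumps of level $n$ are the sets $D_z\times(0,\ell_d(z))$, $z\in Z_n$. We show that $f_{\varphi_d}\sim f_{\varphi_{d'}}$ if and only if $X_d$ and $X_{d'}$ are isometric.

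Suppose first that the maps are conjugate. By~\eqref{eq:limit}, the bumps whose level $n$ satisfies $\nu(n)=j$ accumulate, as $n\to\infty$, exactly on the set
\[
\Lambda_j^d=\{(w,s): w\in G,\ 0\leq s\leq e^{-F_j^d(w)}\}.
\]
So the homeomorphism $g$ of Proposition~\ref{prop:nec} maps $\Lambda^d_j$ onto $\Lambda^{d'}_j$ for every $j$. In the notation of Theorem~\ref{thm:fans}, $Y_0^d$ is the union of the components of $\Lambda_0^d$ which are not points, and $Y_j^d=Y_0^d\cap\Lambda_j^d$. Hence $g$ maps each $Y_j^d$ onto $Y_j^{d'}$. By part (ii) of that theorem the spaces are isometric.

Suppose now that the spaces are isometric. Take $\psi_0$ and $r$ from Theorem~\ref{thm:fans}(i). Extend $\psi_0$ to $T$ by Lemma~\ref{lem:haar}, and extend $r$ continuously to $Z$. Since $T(C)=C$, we have $F_j^{d'}\circ T=F_j^d+r$ on all of $G$. Let $\psi$ be given by Lemma~\ref{lem:match}, and put $\rho=e^{-r}$.

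For $w\in G$, let $\theta_w$ be the increasing homeomorphism of $[0,2]$ which equals $s\mapsto\rho(w)s$ on $[0,\min\{1,1/\rho(w)\}]$ and is affine on the rest. It depends continuously on $w$.

For $z\in Z_n$, let $w\in G$ be a nearest point, and write $\ell=\ell_d(z)$ and $\ell'=\ell_{d'}(\psi z)$. Let $\theta_z$ map $[0,\ell]$ linearly onto $[0,\ell']$. On $[\ell,2]$ let it be $\theta_w$ followed by the increasing affine map of $[\theta_w(\ell),2]$ onto $[\ell',2]$. By Lemma~\ref{lem:match}, $\ell'-\rho(w)\ell\to0$ as $n\to\infty$. Since $\ell,\ell'\leq1$, this gives $\ell\leq\min\{1,1/\rho(w)\}+o(1)$. Therefore $\theta_z-\theta_w\to0$ uniformly.

Put $\theta_x=\theta_z$ for $x\in\overline{D_z}$, and $\theta_x=\id$ for $|x|\geq10$. Then $x\mapsto\theta_x$ is a continuous map from a closed subset of $\RR^{k-1}$ to the set of increasing homeomorphisms of $[0,2]$. This set is convex in the space of continuous functions. By Dugundji's theorem~\cite{Du}, the map extends continuously to $\RR^{k-1}$ with values in the same set. Extend each $\theta_x$ to $\RR$ by the identity.

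Let $\widehat\Psi$ be the homeomorphism of $\RR^{k-1}$ obtained from $\psi$ by Lemma~\ref{lem:klee}, and let $\widehat\Psi_t$ be its Alexander isotopy. Let $t(s)$ be continuous, equal to $1$ on $[0,2]$ and to $0$ off $[-1,3]$. Then
\[
\Psi(x,s)=\bigl(\widehat\Psi_{t(s)}(x),\ \theta_x(s)\bigr)
\]
is a homeomorphism supported in $\Delta$. It maps $D_z\times(0,\ell)$ onto $D_{\psi z}\times(0,\ell')$, isometrically in $x$ and linearly in $s$. Hence $\varphi_{d'}\circ\Psi=\varphi_d$, and Proposition~\ref{prop:suff} gives $f_{\varphi_d}\sim f_{\varphi_{d'}}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For (i), apply Theorem~\ref{thm:first} with $K=\{0\}$ and $Z_n=\{1/n\}$. Here $\psi$ must be the identity. So $f_c\sim f_{c'}$ if and only if $c(1/n)-c'(1/n)\to0$, and Theorem~\ref{thm:hjorth} applies. Part (ii) follows from Theorems~\ref{thm:second} and~\ref{thm:cg}. Part (iii) follows from Theorems~\ref{thm:third} and~\ref{thm:gk}, together with the upper bound in Subsection~\ref{ss:borel}.
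\end{proof}

\appendix
\section{Fans and Metric Spaces}\label{s:fans}
We show that a complete separable metric space can be encoded by a sequence of fans of segments. No dynamics is involved.

\begin{thm}\label{thm:fans}
To each pseudometric $d\leq1$ on $\NN$ one can attach l.s.c.\ functions $F_j^d\colon C\to[0,\infty]$, $j\geq0$, whose minima on each non-empty clopen set depend continuously on $d$, such that the following hold. Put
\[
Y_j^d=\{(w,s): F_0^d(w)<\infty,\ 0\leq s\leq e^{-F_j^d(w)}\}.
\]
\begin{enumerate}
\item If $X_d$ and $X_{d'}$ are isometric, then there are a homeomorphism $\psi_0$ of $C$ and a continuous function $r\colon C\to\RR$ with $F_j^{d'}\circ\psi_0=F_j^d+r$ for all $j$.
\item We have $Y_j^d\subset Y_0^d$. If some homeomorphism $Y_0^d\to Y_0^{d'}$ maps each $Y_j^d$ onto $Y_j^{d'}$, then $X_d$ and $X_{d'}$ are isometric.
\end{enumerate}
\end{thm}

Let $P=X_d^\NN$, with the complete metric $\varrho(\xi,\xi')=\sum_{a\geq1}2^{-a}d(\xi_a,\xi'_a)\leq1$. Fix once and for all an enumeration of the eventually constant sequences of positive integers. It gives a dense sequence $(p_i)$ in $P$, and each $\varrho(p_i,p_{i'})$ is continuous in $d$. By a fixed homeomorphism we identify $C$ with the Cantor set
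\[
\prod_{n\geq1}\Bigl(\{1,\ldots,n\}\times\bigl\{0,\tfrac1n,\tfrac2n,\ldots,n\bigr\}\Bigr).
\]
In this appendix, cylinders refer to this product.

We think of $w=((i_n,e_n))_{n\geq1}$ as a path in $P$ which moves to $p_{i_n}$ at step $n$, and pays the distance travelled plus a surcharge $e_n$. With $i_0=1$, put
\[
E_n(w)=\sum_{l=1}^n\bigl(\varrho(p_{i_{l-1}},p_{i_l})+e_l\bigr),\qquad E(w)=\lim_{n\to\infty}E_n(w).
\]
We call $E(w)$ the \emph{cost} of $w$. If it is finite, then $w$ has a \emph{label} $\xi(w)=\lim p_{i_n}$, and
\begin{equation}\label{eq:tail}
\varrho(p_{i_n},\xi(w))\leq E(w)-E_n(w).
\end{equation}
The \emph{terminal point} of a cylinder of length $n$ is its element which continues with $(i_n,0)$ for ever.

Let $\lambda\colon P\to[0,1]$ be $1$-Lipschitz. The continuous functions $E_n(w)+\lambda(p_{i_n})$ are non-decreasing in $n$. So their limit $E+\lambda\circ\xi$, which is $\infty$ where $E=\infty$, is l.s.c. Its minimum on a cylinder is attained at the terminal point.

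Let $\lambda_0=0,\lambda_1,\lambda_2,\ldots$ be a fixed list of the rational constants in $[0,1]$ and of the $1$-Lipschitz functions
\[
\lambda_{ab}(\xi)=2^{-b}d(\xi_a,\xi_b),\qquad a<b.
\]
Define $F_j^d=E+\lambda_j\circ\xi$. These functions have the stated continuity in $d$, and $F_j^d\geq F_0^d$. Objects attached to $d'$ will carry a prime.

\begin{lem}[Branching]\label{lem:branch}
Let $w$ be a terminal point, let $\zeta\in P$, let $c\geq\varrho(\zeta,\xi(w))$ and let $\e>0$. For all large $n$ there is a cylinder of length $n$ whose first $n-1$ entries are those of $w$, whose last entry has $e_n>0$, and whose terminal point $w^*$ satisfies
\[
\varrho(\xi(w^*),\zeta)\leq\e,\qquad |E(w^*)-E(w)-c|\leq2\e .
\]
For different large $n$ these cylinders are disjoint, and they do not contain $w$.
\end{lem}
\begin{proof}
Choose $p_i$ within $\e$ of $\zeta$. Let $n\geq\max\{i,c+1,1/\e\}$ be beyond the step at which $w$ becomes constant. Take $i_n=i$, and let $e_n$ be the least positive multiple of $1/n$ which is at least $c-\varrho(\xi(w),p_i)$. The cost of this step lies in $[c,c+2\e]$. The last statement holds because $w$ pays no surcharge at large $n$.
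\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fans}(i)]
An isometry $X_d\to X_{d'}$ induces an isometry $P\to P'$ which preserves every $\lambda_j$. We use it to identify $P$ with $P'$. It suffices to find $\psi_0$ and $r$ such that $E'\circ\psi_0=E+r$, and $\xi'\circ\psi_0=\xi$ wherever $E<\infty$.

A \emph{cell} is a clopen set $U$ together with a terminal point $w_U\in U$, called its \emph{peak}, such that
\begin{equation}\label{eq:cell}
E(w)\geq E(w_U)+\varrho(\xi(w),\xi(w_U))\qquad\text{for all $w\in U$ of finite cost.}
\end{equation}
By~\eqref{eq:tail}, a cylinder with its terminal point is a cell. A clopen subset of a cell which contains the peak is again a cell.

We construct successively finer finite partitions $\mathcal U_n$ and $\mathcal V_n$ of $C$ into cells, for $d$ and $d'$ respectively. They come with bijections $\mathcal U_n\to\mathcal V_n$ which respect inclusions. For $n\geq1$ all cells will have diameter at most $2^{-n}$. For each matched pair $(U,V)$ of stage $n$ we require
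\begin{equation}\label{eq:pair}
\varrho(\xi(w_U),\xi'(w_V))\leq2^{-n}.
\end{equation}
Let $r_n$ be the function equal to $E'(w_V)-E(w_U)$ on $U$. At stage $0$ both partitions are trivial.

Let $(U,V)$ be a matched pair of stage $n$, and put $\e=2^{-n}$. Partition $U$ and $V$ into cylinders $U_i$ and $V_l$ of diameter at most $\e/2$. Take them so long that $w_U$ and $w_V$ are the terminal points of the cylinders containing them. Put $c_i=E(w_{U_i})-E(w_U)$. By~\eqref{eq:cell} and~\eqref{eq:pair},
\[
c_i+\e\geq\varrho(\xi(w_{U_i}),\xi'(w_V)).
\]
Apply Lemma~\ref{lem:branch} at $w_V$, with target $\xi(w_{U_i})$, cost $c_i+\e$ and precision $\e/2$. This gives a cylinder $V_i^*$ for each $i$. We take these cylinders to be disjoint and to lie inside the $V_l$ which contains $w_V$. Symmetrically we obtain, for each $l$, a cylinder $U_l^*$ inside the $U_i$ which contains $w_U$.

The matched pairs of stage $n+1$ are
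\[
\Bigl(U_i\setminus\bigcup_lU_l^*,\ V_i^*\Bigr)\qquad\text{and}\qquad\Bigl(U_l^*,\ V_l\setminus\bigcup_iV_i^*\Bigr).
\]
The removed cylinders contain none of the peaks $w_{U_i}$ and $w_{V_l}$, so all these sets are cells. They partition $U$ and $V$, and they satisfy~\eqref{eq:pair} for $n+1$. Moreover $|r_{n+1}-r_n|\leq2\e$ on $U$. This completes the induction.

The matched partitions define a homeomorphism $\psi_0$ of $C$, and the functions $r_n$ converge uniformly to a continuous function $r$. Given $w$, let $w_n$ be the peak of the cell of $\mathcal U_n$ which contains $w$. Then $w_n\to w$ and $E(w_n)\leq E(w)$. By lower semicontinuity $E(w_n)\to E(w)$. If $E(w)<\infty$, then~\eqref{eq:cell} also gives $\xi(w_n)\to\xi(w)$. The same holds for $\psi_0(w)$ and the cells of $\mathcal V_n$. Passing to the limit in the definition of $r_n$ and in~\eqref{eq:pair} gives the two required identities.
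\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fans}(ii)]
Let $g$ be such a homeomorphism. The components of $Y_0^d$ are the segments $\{w\}\times[0,e^{-E(w)}]$ with $E(w)<\infty$. So $g$ maps the segment over $w$ onto the segment over some point $w'$.

The \emph{tip} $(w,e^{-E(w)})$ is the only end point of its segment which does not belong to every $Y_j^d$. So $g$ restricts to a homeomorphism between the sets of tips $\mathcal T$ and $\mathcal T'$. On the segment over $w$ we have $Y_i^d\subset Y_j^d$ if and only if $\lambda_i(\xi(w))\geq\lambda_j(\xi(w))$. Comparing each $\lambda_{ab}$ with the rational constants, we find that
\begin{equation}\label{eq:matrix}
d(\xi(w)_a,\xi(w)_b)=d'(\xi'(w')_a,\xi'(w')_b)\qquad\text{for all }a,b.
\end{equation}

The set $\mathcal T$ is the graph of the semicontinuous function $e^{-E}$, restricted to where this function is positive. So it is a $G_\delta$ subset of $C\times[0,1]$, and hence a Baire space. A sequence of tips converges exactly when both the paths and their costs converge to those of a tip. By~\eqref{eq:tail}, the label $\xi$ is continuous on $\mathcal T$.

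The preimage under $\xi$ of any dense subset of $P$ with non-empty interior in every ball is dense in $\mathcal T$; in particular this holds for dense open sets. Indeed, the terminal points of the cylinders containing $w$ converge to $w$ in $\mathcal T$. By Lemma~\ref{lem:branch}, we can branch off such a point, arbitrarily late and at arbitrarily small cost, to a label in a given dense open set. Hence the preimage of a residual subset of $P$ is residual in $\mathcal T$.

The sequences which are dense in $X_d$ form a residual subset of $P$, and likewise for $d'$. So there is a tip $w$ such that $\xi(w)$ is dense in $X_d$ and $\xi'(w')$ is dense in $X_{d'}$. By~\eqref{eq:matrix}, the correspondence between these two sequences extends to an isometry $X_d\to X_{d'}$.
\end{proof}

\end{document}
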